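# Torsion and the composition of transfers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\xrightarrow{f}E\xrightarrow{g}B$ be fibrations whose fibres are finite complexes. We show that the Becker–Gottlieb transfer of $g\circ f$ need not be the composite of the transfers of $f$ and $g$. The two can differ in every non-zero homology theory, with $B$ a sphere and $f$ a circle bundle. No other definition repairs this: integration against the Pfaffian form has no functorial, homotopy invariant extension from smooth bundles to fibrations. The difference is governed by a trace $\omega(g)$ of the parametrized Whitehead torsion of $g$. For simply connected fibres we prove that $\omega(g)$ is the complete obstruction. For 2-connected formal fibres over a sphere, functoriality characterizes bundles of compact manifolds, up to positive multiples.

## 0. Introduction

Let $g:E\to B$ be a smooth bundle of closed oriented manifolds, and let $\operatorname{Pf}$ be the Pfaffian form of its vertical tangent bundle. Integration over the fibre defines
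$$H^*(E;\mathbb R)\to H^*(B;\mathbb R),\qquad a\mapsto\int_{E/B}a\wedge \operatorname{Pf}.\tag{0.1}$$
An integral of this kind is the first term in the fibration formula for torsion of Lück, Schick and Thielmann [LST]. It is also the push-forward in the Bismut–Lott index theorem [BL] and in Ma's extension of that formula to families [Ma].

The formula of [LST] has a version for fibrations, and so does (0.1). Call a space *finite* if it is homotopy equivalent to a finite CW-complex. Fibres will always be homotopy fibres. Becker and Gottlieb [BG1, BG2] assign to every map $g$ with finite fibres a stable map
$$\operatorname{trf}(g):\Sigma^\infty B_+\to\Sigma^\infty E_+,$$
which induces (0.1) for smooth bundles. The functoriality problem asks whether
$$\operatorname{trf}(g\circ f)\simeq \operatorname{trf}(f)\circ \operatorname{trf}(g)\tag{0.2}$$
whenever $f:X\to E$ also has finite fibres. This is the multiplicativity of the Euler characteristic in families. The answer is no.

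**Theorem 0.3.** *For every $n\ge2$ there are a fibration $g:E\to S^n$ with fibre $\mathbb{CP}^2\vee S^{n-1}\vee S^N$ for some $N$, a principal $S^1$-bundle $f:X\to E$ and a map $q:X\to S^n$ with the following properties. The transfer $\operatorname{trf}(f)$ is null, while*
$$\Sigma^\infty S^n\to\Sigma^\infty S^n_+\xrightarrow{\operatorname{trf}(g\circ f)}\Sigma^\infty X_+\xrightarrow{q}\Sigma^\infty S^n$$
*has degree $\pm1$. Hence (0.2) fails in every non-zero homology theory.*

For $n\ge3$ all these spaces are simply connected. One might suspect that the transfer has been defined wrongly for maps which are not bundles. The next result excludes this.

**Theorem 0.4.** *There are a closed simply connected smooth manifold $M$, a free smooth circle action with quotient map $f:M\to M/S^1$, and a map $g:M/S^1\to S^4$ with finite fibres, such that $g\circ f$ is homotopic to a smooth bundle projection for which (0.1) is non-zero.*

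The Pfaffian form of a circle bundle is zero, so we obtain:

**Corollary 0.5.** *Consider homotopy classes of maps with finite fibres between closed simply connected smooth manifolds. No rule assigns to each such $g:E\to B$ a linear map $H^*(E;\mathbb R)\to H^*(B;\mathbb R)$, respects composition, and agrees with (0.1) on smooth bundles.*

We now describe the obstruction. The topological formula in [LST] assumes that a class in $H^1(B;\operatorname{Wh}(E))$ vanishes. That class records the Whitehead torsion of the fibre transport. Dwyer, Weiss and Williams [DWW] constructed a parametrized torsion which also sees the higher cells of $B$. We use its trace in the free loop spaces of the fibres $F_b$,
$$\omega(g)\in\pi_0\Gamma\big(B;\Sigma^\infty (LF_b)_+\big),$$
and call it the *loop torsion*. Here $\Gamma$ denotes sections. Definition 2.2 gives a direct construction without $K$-theory.

Say that $g$ *composes* if (0.2) holds for every pull-back $g':E'\to B'$ of $g$ to a finite base and every $f:X\to E'$ with finite fibres.

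**Theorem 0.6.** *Let $g:E\to B$ have a finite base and finite simply connected fibres. Then $g$ composes if and only if $\omega(g)=0$.*

A *positive multiple* of a fibration over $S^n$ is its pull-back along a self-map of positive degree.

**Corollary 0.7.** *Let $g$ be a fibration over $S^n$, $n\ge2$, whose fibre is finite, 2-connected and rationally formal. Some positive multiple of $g$ composes if and only if some positive multiple of $g$ is fibre homotopy equivalent to a bundle of compact topological manifolds, possibly with boundary.*

The proof of Theorem 0.3 is a computation with Whitehead products. A triple product in the fibre of $g$ becomes a sum of twofold products in the circle bundle, and cup products then detect it. For Theorem 0.6 we approximate the path spaces of the fibres by finite spectra, and build from these a fibration $f$ which detects $\omega(g)$.

Formula (0.2) is classical for suitable fibre bundles; see [D] and [LMS, IV.7]. Klein and Malkiewich published a proof for all fibrations and later reported a gap in it [KM]. With Ramzi they proved (0.2) on $\pi_0$, even for finitely dominated fibres [KMR]. Further cases are due to Carmeli, Cnossen, Ramzi and Yanovski [CCRY]. To our knowledge the general problem has remained open. We do not decide it for one-dimensional $B$.

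Section 2, and with it the "if" part of Theorem 0.6, reformulates results of Ponto–Shulman [PS], Lind–Malkiewich [LM] and [CCRY]. We include a short proof, based on the idea behind Klein's dualizing spectrum [K]. Twisting a wedge $K\vee S^N$ by a stable homotopy class of $\Omega K$ is a standard device from Waldhausen's work [Wa]. Our approximation of path spaces is the cubical form of the Eilenberg–Moore construction [R].

The sections are:

1. Transfer and traces
2. Loop torsion and the composition formula
3. Fibrations over spheres
4. Bundles of closed manifolds
5. Detecting loop torsion by transfers
6. Loop torsion and manifold bundles

## 1. Transfer and traces

This section fixes notation and recalls how to compute the transfer in cohomology.

We work in the $\infty$-categories of spaces and spectra and write $\mathbb S[Y]=\Sigma^\infty Y_+$. A fibration over $B$ is a functor $b\mapsto F_b$ to spaces. A *local system* on $B$ is a functor $W$ to spectra, and $\Gamma(B;W)=\lim_BW$. It is *finite* if its values are finite spectra.

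A finite local system $P$ is dualizable. A map $\alpha:P\to P\otimes Z$ therefore has a trace $\operatorname{tr}(\alpha)\in\pi_0\Gamma(B;Z)$, namely its image under
$$\operatorname{Hom}(P,P\otimes Z)\xleftarrow{\ \simeq\ }P^\vee\otimes P\otimes Z\longrightarrow Z.$$

**Definition 1.1** ([BG2]). Let $g:E\to B$ have finite fibres. The *fibrewise transfer* $t(g)\in\pi_0\Gamma(B;\mathbb S[F_b])$ is the trace of the diagonal $\Delta:\mathbb S[F_b]\to\mathbb S[F_b]\otimes\mathbb S[F_b]$. Its colimit over $B$ is $\operatorname{trf}(g):\mathbb S[B]\to\mathbb S[E]$.

The transfer of a principal $S^1$-bundle over a finite base is null. Indeed, it is the fixed point transfer [D] of the identity, which is fibrewise homotopic to the fixed point free map given by $-1\in S^1$.

Cohomology has integer coefficients from now on.

**Lemma 1.2.** *Let $p:X\to B$ have finite fibres. Suppose that homogeneous classes $e_i\in H^*(X)$ restrict to a $\mathbb Z$-basis of the cohomology of each fibre. For $a\in H^d(X)$ write $ae_i=\sum_jp^*(r_{ij})e_j$. Then*
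$$\operatorname{trf}(p)^*(a)=\sum_i\pm r_{ii}.$$
*If $d$ is even, the $i$-th sign is $(-1)^{|e_i|}$.*

*Proof.* Tensoring with $H\mathbb Z$ and passing to duals both preserve traces. Hence $\operatorname{trf}(p)^*(a)$ is the trace of multiplication by $a$ on the local system of cochains of the fibres. The $e_i$ identify this local system with the constant system $\bigoplus_i\Sigma^{-|e_i|}H\mathbb Z$. The trace is then the graded trace of the matrix $(r_{ij})$. ∎

## 2. Loop torsion and the composition formula

Here we define $\omega(g)$ and derive the correction term for (0.2).

Let $F$ be a finite space. Limits of spectra over $F$ commute with colimits and tensor products. A local system $Q$ on $F\times F$ therefore has a natural map
$$\delta:\ \lim_x\operatorname*{colim}_yQ(x,y)\xleftarrow{\ \simeq\ }\operatorname*{colim}_y\lim_xQ(x,y)\longrightarrow\operatorname*{colim}_yQ(y,y).\tag{2.1}$$

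Let $\Pi(x,y)$ be the space of paths from $x$ to $y$. Then $\operatorname{colim}_y\Pi(x,y)$ is contractible and $\operatorname{colim}_y\Pi(y,y)=LF$. For $Q=\mathbb S[\Pi]$, the source of $\delta$ is thus $\lim_x\mathbb S$, which contains the constant section $1$. Put
$$R(F)=\delta(1):\mathbb S\to\mathbb S[LF].$$
This is the Reidemeister trace of the identity of $F$. Let $c:F\to LF$ be the inclusion of constant loops, and let $\operatorname{ev}:LF\to F$ be evaluation at the base point of a loop.

**Definition 2.2.** For $g:E\to B$ with finite fibres, let $R(g)$ be the section $b\mapsto R(F_b)$. The *loop torsion* of $g$ is
$$\omega(g)=R(g)-c\circ t(g)\in\pi_0\Gamma(B;\mathbb S[LF_b]).$$

It is natural under pull-back.

Let $P$ be a finite local system on $F$, and let $\alpha:P\to P\otimes Z$. Write $P(\gamma)$ for the transport along a path $\gamma$. The *character*
$$\operatorname{ch}(\alpha):\mathbb S[LF]\to\operatorname{colim}_FZ$$
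sends a loop $\gamma$ at $y$ to $\operatorname{tr}(\alpha_y\circ P(\gamma))$. Let $\bar\alpha$ be the induced map
$$\operatorname{colim}P\to\operatorname{colim}(P\otimes Z)\to\operatorname{colim}P\otimes\operatorname{colim}Z.$$

**Lemma 2.3.** *There is a homotopy $\operatorname{tr}(\bar\alpha)\simeq\operatorname{ch}(\alpha)\circ R(F)$, natural in $(F,P,Z,\alpha)$.*

*Proof.* Composing with $Z_y\to\operatorname{colim}Z$, we may assume that $Z$ is constant. Put $Q(x,y)=\operatorname{Hom}(P_x,P_y\otimes Z)$ and $\bar P=\operatorname{colim}P$. Then
$$\operatorname{Hom}(\bar P,\bar P\otimes Z)=\lim_x\operatorname*{colim}_yQ,\qquad \bar P^\vee\otimes\bar P\otimes Z=\operatorname*{colim}_y\lim_xQ.$$
The canonical equivalence between these two spectra is the interchange map in (2.1). On the $y$-th term of the right-hand colimit, evaluation is the projection to $x=y$ followed by the trace for $P_y$. So the trace for $\bar P$ is $\delta$ followed by the pointwise trace.

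The map $\mathbb S[\Pi(x,y)]\to Q(x,y)$ given by $\gamma\mapsto\alpha_y\circ P(\gamma)$ sends $1$ to $\bar\alpha$. The claim now follows from the naturality of $\delta$. ∎

Let $f:X\to E$ have finite fibres $X_y$. Take $P_y=Z_y=\mathbb S[X_y]$ and $\alpha=\Delta$. The character is then a map of local systems on $B$,
$$\Lambda_f:\mathbb S[LF_b]\to\mathbb S[(gf)^{-1}(b)].$$
Its restriction $\Lambda_f\circ c$ to constant loops is the colimit of $t(f)$ over $F_b$, which we again denote by $t(f)$.

**Proposition 2.4.** *We have $\operatorname{ev}\circ\,\omega(g)=0$ and*
$$t(g\circ f)=t(f)\circ t(g)+\Lambda_f\circ\omega(g).$$
*In particular, $g$ composes if $\omega(g)=0$.*

*Proof.* Here $\bar\alpha$ is the diagonal of the fibre of $gf$. Lemma 2.3 gives $t(gf)=\Lambda_f\circ R(g)$, which is the displayed formula. The case $f=\operatorname{id}$ gives the first assertion. Taking colimits over the base gives the last one. ∎

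**2.5.** Let $P$ be a finite local system on $E$, let $Z$ be a local system on $B$, and let $\alpha:P\to P\otimes g^*Z$. Define
$$D_g(P,\alpha)\in\pi_0\Gamma(B;Z)$$
to be the image of $\omega(g)$ under $\operatorname{ch}(\alpha)$ followed by $\operatorname{colim}_{F_b}Z_b\to Z_b$.

This class is natural in $B$ and $Z$, additive in the pair $(P,\alpha)$, and unchanged by even suspensions of the pair. It vanishes if the pair is pulled back from $B$. In that case the character factors through $\operatorname{ev}$, which kills $\omega(g)$.

## 3. Fibrations over spheres

This section contains the proof of Theorem 0.3. We start with two facts about Whitehead products. For $u\in\pi_1$ our convention is $[u,\gamma]=u\cdot\gamma-\gamma$.

**3.1.** A fibration $E\to S^n$, $n\ge2$, with fibre $F$ and a section $\zeta$ is classified by a clutching element $\varphi\in\pi_{n-1}(\operatorname{Aut}_*(F),\operatorname{id})$. The section makes $\pi_*(F)\to\pi_*(E)$ injective.

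For $\gamma\in\pi_j(F)$ with $j\ge2$, composition with $\gamma$ gives an element
$$\varphi(\gamma)\in\pi_{n-1}(\Omega^jF,\gamma)\cong\pi_{n+j-1}(F).$$
One has $[\zeta,\gamma]=\pm\varphi(\gamma)$; see [J]. The homotopy is supplied by the top cell of $D^n\times S^j$, mapped into $E=F\cup_\varphi(D^n\times F)$.

If $F$ is a finite wedge of simply connected spheres, then $\operatorname{Aut}_*(F)$ is a union of components of a product of spaces $\Omega^jF$. The fibration is then determined by the products of $\zeta$ with the wedge summands.

Below, cohomology classes are evaluated on homotopy classes through the Hurewicz map. The value is zero if the degrees differ.

**Lemma 3.2.** *Let $\beta_i\in\pi_{k_i}(Y)$ and $\gamma_i\in\pi_{l_i}(Y)$, where $k_i+l_i=k+l$ and $l_i>k\ge1$. Suppose $\sum_i[\beta_i,\gamma_i]=0$. Then there are $h\in H_{k+l}(Y)$ and signs $\epsilon_i$ such that*
$$\langle ab,h\rangle=\sum_i\epsilon_i\langle a,\beta_i\rangle\langle b,\gamma_i\rangle\qquad\text{for all }a\in H^k(Y),\ b\in H^l(Y).$$

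*Proof.* Attach a $(k+l)$-cell to $\bigvee_i(S^{k_i}\vee S^{l_i})$ along the sum of the Whitehead products. The resulting complex $C$ maps to $Y$. Let $h$ be the image of its top class.

The complex $C$ maps to each $S^{k_i}\times S^{l_i}$ with degree $\pm1$ on the top cell. It also retracts onto the wedge of any two spheres with different indices $i$. These maps determine the required cup products in $C$. ∎

**3.3. The construction.** Fix $n\ge2$, an integer $m$, and an even integer $N\ge2n+6$. Put
$$K=\mathbb{CP}^2\vee S^{n-1},\qquad F=K\vee S^N.$$
Let $w\in\pi_2(F)$, $u\in\pi_{n-1}(F)$ and $v\in\pi_N(F)$ be the classes of $\mathbb{CP}^1$, $S^{n-1}$ and $S^N$.

The self-maps of $F$ which fix $K$ form the space $\Omega^NF$. By 3.1 there is therefore a fibration $g:E\to S^n$ with fibre $F$ which contains $S^n\times K$ and whose section $\zeta=S^n\times\{*\}$ satisfies
$$[\zeta,v]=m\,[w,[u,v]].$$
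The retraction $F\to K$ kills this element. So it extends to a map $r:E\to K$ which is the projection on $S^n\times K$.

Let
$$\widetilde K=S^5\cup_{S^1}(S^1\times S^{n-1})$$
be the circle bundle over $K$ pulled back from the Hopf bundle over $\mathbb{CP}^2$. Let $f:X\to E$ be its pull-back along $r$. Then $X$ contains $S^n\times\widetilde K$, and the fibre of $gf$ is
$$\widetilde F=\widetilde K\cup_{S^1}(S^1\times S^N).$$
Its reduced homology is free on the classes of $S^5$, $S^{n-1}$, $S^1\times S^{n-1}$, $S^N$ and $S^1\times S^N$. Define $q$ as the composite
$$X\to\widetilde K\to\widetilde K/(S^5\cup S^{n-1})=S^n.$$

Put $u'=[u,w]$ and $v'=[w,v]$. The map $\pi_j(X)\to\pi_j(E)$ is bijective for $j\ne2$. For $j=2$ it is injective, with image the kernel of the Euler class. Hence $\zeta,u,u',v,v'$ lift uniquely to $X$, and we use the same names for the lifts. The class $w$ does not lift.

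**Lemma 3.4.**

1. *The Hurewicz images of $u'$ and $v'$ in $\widetilde F$ are $\pm[S^1\times S^{n-1}]$ and $\pm[S^1\times S^N]$.*
2. *In $\pi_*(X)$ we have $[\zeta,v]=\pm m[u',v_1]\pm m[u,v']$. Here $v_1=v$ if $n\ge3$, and $v_1=u\cdot v$ if $n=2$.*
3. *We have $2[\zeta,v']=0$. If $m$ is even, then $[\zeta,v']=0$.*

*Proof.* (1) By naturality it suffices to consider the circle bundle $S^3\cup_{S^1}(S^1\times S^j)$ over $S^2\vee S^j$. The bundle $S^3\times S^j$ over $S^2\times S^j$ arises from it by attaching cells of dimensions $j+2$ and $j+3$. The first of these is attached along the lifted Whitehead product. Its Hurewicz image therefore generates the kernel of the induced map on $H_{j+1}$. This kernel is $\mathbb Z\cdot[S^1\times S^j]$.

The remaining claims may be checked in $\pi_*(E)$.

(2) For $n\ge3$ this is the Jacobi identity. For $n=2$ we have $w=u\cdot w-u'$, and hence
$$[w,u\cdot v-v]=u\cdot v'-[u',u\cdot v]-v'=[u,v']-[u',v_1].$$

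(3) Put $\gamma=[u,v]$. Since $[\zeta,w]=0$, the Jacobi identity gives $[\zeta,v']=\pm m[w,[w,\gamma]]$. It also gives
$$2[w,[w,\gamma]]=\pm[[w,w],\gamma].$$
The right side vanishes because $\pi_3(\mathbb{CP}^2)=0$. ∎

Let $z\in H^n(S^n)$ be the generator, viewed also in $H^n(X)$ through $gf$. Put $a=q^*z$. Then
$$\langle z,\zeta\rangle=1,\qquad\langle z,u'\rangle=0,\qquad\langle a,\zeta\rangle=0,\qquad\langle a,u'\rangle=\pm1.$$

**Proposition 3.5.** *There are classes in $H^*(X)$ restricting to a basis of $H^*(\widetilde F)$ for which the matrix of multiplication by $a$ has the following diagonal. The entry at the basis element of degree $N$ is $\pm mz$, and all other entries are zero.*

*Proof.* Consider the Wang sequence
$$H^j(X)\to H^j(\widetilde F)\to H^{j-n+1}(\widetilde F)\to H^{j+1}(X).$$
Since $H^{N-n+1}(\widetilde F)=0$, there is $b\in H^N(X)$ with $\langle b,v\rangle=1$. Apply Lemma 3.2 to the relation in Lemma 3.4(2). As $v_1$ and $v$ have the same Hurewicz image, we obtain a class $h$ with
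$$\langle zb,h\rangle=\pm1,\qquad\langle ab,h\rangle=\pm m.\tag{3.6}$$

There is also $b'\in H^{N+1}(X)$ with $\langle b',v'\rangle=1$. For $n\ge3$ this holds because $H^{N-n+2}(\widetilde F)=0$. For $n=2$, the map $H^N(\widetilde F)\to H^{N+2}(X)$ sends a generator to $\pm zb$. It is injective by (3.6), so the preceding map in the Wang sequence is zero.

Apply Lemma 3.2 to the relation $[2\zeta,v']=0$. This gives a class $h'$ with
$$\langle zb',h'\rangle=\pm2,\qquad\langle ab',h'\rangle=0.\tag{3.7}$$

Take as basis $b$, $b'$ and the pull-back of a homogeneous basis of $H^*(\widetilde K)$. By the Leray–Hirsch theorem,
$$H^{N+n}(X)=\mathbb Z\cdot zb,\qquad H^{N+n+1}(X)=\mathbb Z\cdot zb'.$$
Thus (3.6) and (3.7) give $ab=\pm m\,zb$ and $ab'=0$. Finally, $a$ comes from $\widetilde K$. It therefore sends each remaining basis element to an integral combination of basis elements of higher degree. ∎

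*Proof of Theorem 0.3.* Take $m=1$. The map $\operatorname{trf}(f)$ is null because $f$ is a principal circle bundle. Lemma 1.2 and Proposition 3.5 give
$$\operatorname{trf}(gf)^*(q^*z)=\pm z,$$
which is the assertion about the degree. So $\operatorname{trf}(gf)$ is split injective on the reduced homology of $S^n$ in every homology theory, whereas $\operatorname{trf}(f)\circ\operatorname{trf}(g)$ is zero. ∎

## 4. Bundles of closed manifolds

We now prove Theorem 0.4. Use construction 3.3 with $n=4$ and $m=2$, and let $d$ be a large odd integer.

**Lemma 4.1.** *The fibration $X\to S^4$ is fibre homotopy equivalent to a smooth bundle $V'\to S^4$. Its total space can be chosen compact, stably parallelizable and of dimension $d+1$, with simply connected boundary.*

*Proof.* The fibre $\widetilde F$ is simply connected. By Lemma 3.4(1), the classes $u$, $u'$, $S^5$, $v'$ and $v$ give an equivalence
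$$Y\vee S^N\simeq\widetilde F,\qquad Y=S^3\vee S^4\vee S^5\vee S^{N+1}.$$
The product of $\zeta$ with each sphere of $Y$ is zero. For the first three this holds because $X$ contains $S^4\times\widetilde K$. For the last it is Lemma 3.4(3). By Lemma 3.4(2),
$$[\zeta+\beta,v]=\gamma,\qquad\text{where }\beta=\pm2u'\in\pi_4(Y),\quad\gamma=\pm2[u,v']\in\pi_{N+3}(Y).$$
According to 3.1, these relations determine the fibration.

We realize them by attaching $S^4\times D^N$ fibrewise to $S^4\times Y$ along a map $\psi:S^4\times S^{N-1}\to Y$. First take $\psi=\beta\circ\operatorname{pr}$. The result is $S^4\times Y$ with $S^4\times S^N$ glued on along the graph of $\beta$. Its last cell is attached by $[\zeta+\beta,v]$.

Now alter $\psi$ by $\pm\gamma$ on a small disc away from the fibre over the base point. For the correct sign, the last cell is attached by $[\zeta+\beta,v]-\gamma$. The required relations then hold.

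It remains to thicken this construction. Let $W\subset\mathbb R^{d-3}$ be a smooth regular neighbourhood of $Y$. For large $d$, general position deforms $\psi$ to a family of embeddings $S^{N-1}\to\partial W$ parametrized by $S^4$.

The framings of $W$ and $D^N$ give a stable trivialization of the normal bundle of this family. For large $d$ it comes from an actual trivialization. Use it to attach $N$-handles fibrewise to $S^4\times W$, and round the corners. The stable framing extends over the handles. All handles have large codimension, so the boundary is simply connected. ∎

*Proof of Theorem 0.4.* Let $U\subset\mathbb R^d$ be a smooth regular neighbourhood of a finite complex equivalent to $E$. Let $V\to U$ be the smooth principal circle bundle corresponding to $X\to E$. Then $V$ is parallelizable, has dimension $d+1$, and has simply connected boundary.

Both $V$ and $V'$ are thickenings of the simply connected finite complex $X$. Thickenings of dimension greater than $2\dim X$ are classified by their stable tangent bundles [W, §5]. Hence there is a diffeomorphism $V\cong V'$ compatible with the equivalences to $X$.

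Let $M$ be the double of $V$. It is closed and simply connected. It carries a free circle action, whose quotient is the double of $U$. Define $g$ on this quotient by the fold map followed by $U\simeq E\to S^4$. Since $M$ is also the fibrewise double of $V'$, the composite $M\to M/S^1\to S^4$ is homotopic to a smooth bundle projection $p$.

Next we compute cohomology as a module over $H^*(S^4)=\mathbb Z[z]/(z^2)$. The fold map gives a splitting of $H^*(V)$-modules
$$H^*(M)=H^*(V)\oplus H^*(V,\partial V).$$
The first summand is free over $H^*(S^4)$ on the basis $e_i$ of Proposition 3.5. By Lefschetz duality the second is free on classes $e_i^\dagger$ satisfying
$$\langle ze_je_i^\dagger,[V]\rangle=\delta_{ij},\qquad\langle e_je_i^\dagger,[V]\rangle=0.$$

The Wang sequence shows that $H^*(E)$ is free over $H^*(S^4)$ as well. The same argument, applied to $U$, shows that $H^*(M/S^1)$ is free. The Eilenberg–Moore spectral sequences of $p$ and $g$ therefore collapse, and the module bases restrict to bases of the cohomology of the fibres. In particular, the fibre of $g$ is simply connected with finitely generated total homology, so it is finite.

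Multiplication by $a$ has the same diagonal entry at $e_i^\dagger$ as at $e_i$, namely $\langle ae_ie_i^\dagger,[V]\rangle z$. These two basis elements have degrees of equal parity, because their degrees add up to $d-3$. Lemma 1.2 and Proposition 3.5 now give
$$\operatorname{trf}(p)^*(a)=\pm4z\neq0.\qquad∎$$

## 5. Detecting loop torsion by transfers

This section proves Theorem 0.6. We first detect $\omega(g)$ by a finite local system, and then replace the local system by a fibration.

**Lemma 5.1.** *Let $F$ be finite and simply connected, and let $\ell\ge1$. There are finite spectra $P_{x,y}$ and $\ell$-connected maps*
$$\kappa:\mathbb S[\Pi(x,y)]\to P_{x,y},$$
*natural in $(F,x,y)$.*

*Proof.* Choose $\ell$ open intervals with disjoint closures in $(0,1)$. For $I\subset\{1,\dots,\ell\}$, remove from $[0,1]$ the intervals indexed by $I$. Let $C_I$ be the space of maps from the remainder to $F$ which send $0$ to $x$ and $1$ to $y$. Then $C_\emptyset=\Pi(x,y)$, and $C_I\simeq F^{|I|-1}$ for $I\ne\emptyset$.

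Under restriction the $C_I$ form a strongly cartesian cube. Its edges have fibre $\Omega F$, so they are 1-connected. By the dual Blakers–Massey theorem [G2, Theorem 2.4], a strongly cartesian $\ell$-cube with 1-connected edges is $(2\ell-1)$-cocartesian. The cube of spectra $\mathbb S[C_I]$ is therefore $\ell$-cartesian. Put
$$P_{x,y}=\lim_{I\ne\emptyset}\mathbb S[C_I].$$
This is a finite limit of finite spectra. ∎

**Lemma 5.2.** *Let $g$ be as in Theorem 0.6, and suppose $\omega(g)\ne0$. Let $g_1:E\times_BE\to E$ be the projection $(x,y)\mapsto x$. There are finite local systems $P$ on $E\times_BE$ and $Z$ on $E$, and a map $\alpha:P\to P\otimes g_1^*Z$, such that $D_{g_1}(P,\alpha)\ne0$.*

*Proof.* Apply Lemma 5.1 to the fibres of $g$, with $\ell>\dim B$. This defines $P$. Put
$$Z_x=\operatorname*{colim}_{y\in F_{g(x)}}\operatorname{End}(P_{x,y}).$$
The trace pairing on $\operatorname{End}(P)$ is perfect. Hence the structure map $\operatorname{End}(P_{x,y})\to Z_x$ has the form $\phi\mapsto\operatorname{tr}(\alpha\circ\phi)$ for a map $\alpha:P\to P\otimes g_1^*Z$.

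Identify $\Gamma(E;Z)$ with $\Gamma(B;\lim_{x\in F_b}Z_x)$. Then $D_{g_1}(P,\alpha)$ is the image of $\omega(g)$ under the map
$$\mathbb S[LF_b]=\operatorname*{colim}_y\mathbb S[\Pi(y,y)]\longrightarrow\lim_x\operatorname*{colim}_y\operatorname{End}(P_{x,y})$$
given by transport in the variable $y$. Follow this map by
$$\lim_x\operatorname*{colim}_y\operatorname{End}(P_{x,y})\xrightarrow{\ \delta\ }\operatorname*{colim}_y\operatorname{End}(P_{y,y})\longrightarrow\operatorname*{colim}_yP_{y,y},$$
where the last arrow evaluates an endomorphism on the image of the constant path under $\kappa$.

For a system $Q(x,y)$ independent of $x$, the map $\delta$ is left inverse to the inclusion of constant sections. By naturality of $\delta$, our composite therefore sends a loop $\gamma$ to
$$P(\gamma)\kappa(\mathrm{const})=\kappa(\gamma).$$
So the composite is $\operatorname{colim}_y\kappa$, which is $\ell$-connected. Since $\ell>\dim B$, it is injective on $\pi_0\Gamma(B;-)$. Thus $D_{g_1}(P,\alpha)\ne0$. ∎

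**Lemma 5.3.** *Let $g:E\to B$ have a finite base and finite fibres. Suppose $D_g(P,\alpha)\ne0$, where $P$ and $Z$ are finite. For some $k$ there is a map $f:X\to E\times S^k$ with finite fibres such that*
$$\Lambda_f\circ\omega(g\times\operatorname{id}_{S^k})\ne0.$$

*Proof.* By Freudenthal's theorem, a sufficiently high suspension of a finite local system over a finite complex is the suspension spectrum of a family of finite pointed complexes. Choose $k\ge2$ and such a family $J$ over $B$ with $\Sigma^\infty J=\Sigma^{k-1}Z$. Put $K=\Sigma J$. After an even suspension of $(P,\alpha)$, we may also write $P=\Sigma^\infty P_0$. The following constructions are natural in the point of $E$, which we omit from the notation.

*Construction of $f$.* Regard $K\vee P_0$ as a retractive space over $K$. Its fibre over the base point is $P_0\wedge(\Omega K)_+$. Its fibrewise suspension spectrum is the left Kan extension $\iota_!P$ along $\iota:*\to K$. On endomorphisms, stabilization is the map
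$$\operatorname{Map}_*\big(P_0,P_0\wedge(\Omega K)_+\big)\to\operatorname{Map}\big(P,P\otimes\mathbb S[\Omega K]\big).$$
Further even suspensions of $P$ make this map as highly connected as we wish.

Consider
$$\nu:\Sigma^{k-1}P\xrightarrow{\ \alpha\ }P\otimes\Sigma^\infty J\to P\otimes\Sigma^\infty\Omega K\to P\otimes\mathbb S[\Omega K].$$
The middle arrow comes from $J\to\Omega\Sigma J$. The last comes from the inclusion of the fibre of the augmentation $\mathbb S[\Omega K]\to\mathbb S$.

Then $1+\nu$ is a family of automorphisms of $\iota_!P$ parametrized by $E\times S^{k-1}$. It lifts to a family of endomorphisms of the retractive space $K\vee P_0$. These lie in the component of the identity, so they are equivalences. Clutching gives a fibration $f:X\to E\times S^k$ with finite fibres $K\vee P_0$, together with a fibrewise retraction to $K$.

*Computation of the diagonal.* Let $\mathcal C$ be the stable $\infty$-category of pairs $(Q,\rho)$, where $Q$ is a spectrum and $\rho:Q\to Q\otimes\Sigma^\infty K$. For a local system $W$ on $K$, the diagonal of $K$ gives a map
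$$\operatorname{colim}W\to\operatorname{colim}W\otimes\mathbb S[K]\to\operatorname{colim}W\otimes\Sigma^\infty K.$$
This defines a colimit-preserving functor $\Phi$ from local systems on $K$ to $\mathcal C$. We have $\Phi(\iota_!P)=(P,0)$ and
$$\operatorname{End}_{\mathcal C}(P,0)=\operatorname{Hom}\big(P,P\otimes(\mathbb S\oplus\Sigma^{-1}\Sigma^\infty K)\big).$$

Since $\Phi$ commutes with tensoring by spectra, its effect on the endomorphisms of $\iota_!P$ is induced by a single map
$$\mathbb S[\Omega K]\to\mathbb S\oplus\Sigma^{-1}\Sigma^\infty K.$$
To identify this map, note that $\Phi(x_!\mathbb S)=(\mathbb S,x)$, naturally in $x\in K$. Looping shows that the map is $\gamma\mapsto(1,\gamma)$, up to the sign convention for loops. Its restriction to $\Sigma^\infty J$ is therefore the canonical equivalence onto the second summand. Hence
$$\Phi(1+\nu)=(1,\pm\alpha).$$

The automorphisms of the form $(1,-)$ arise by looping the map $\rho\mapsto(P,\rho)$. So clutching by $(1,\pm\alpha)$ gives the pair $(P,\pm s\times\alpha)$ over $E\times S^k$. Here $s$ generates the reduced $k$-th stable cohomotopy group of $S^k$.

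*Conclusion.* Let $r:\mathbb S[X_y]\to\Sigma^\infty K=\Sigma^kZ$ be induced by the retraction. The section and the retraction split the pair $(\mathbb S[X_y],(1\otimes r)\Delta)$ as
$$\Phi(\mathbb S_K)\oplus(P,\pm s\times\alpha),$$
where $\mathbb S_K$ is the constant system. The first summand is pulled back from $B$. By 2.5, the image of $\Lambda_f\circ\omega(g\times\operatorname{id})$ under $r$ is
$$\pm s\times D_g(P,\alpha).$$
This is non-zero, since the external product with $s$ is split injective. ∎

*Proof of Theorem 0.6.* If $\omega(g)=0$, apply Proposition 2.4.

Suppose $\omega(g)\ne0$. Lemmas 5.2 and 5.3 and Proposition 2.4 give a pull-back $g':E'\to B'$ to a finite base, and a map $f$ with finite fibres, such that
$$\sigma=t(g'f)-t(f)\circ t(g')\ne0.$$
We must pass from fibrewise transfers to their colimits.

Let $T$ be the double of a Euclidean regular neighbourhood of $B'$. It is a closed stably framed manifold. The map $T\to B'$ has a homotopy section, so the pull-back of $\sigma$ to $T$ is non-zero.

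For every local system $W$ on $T$, Poincaré duality [MS, Chapter 19] says that the map
$$\pi_0\Gamma(T;W)\to\pi_{\dim T}(\operatorname{colim}_TW),\qquad\sigma\mapsto(\operatorname{colim}\sigma)\circ[T],$$
is bijective. Hence the two sides of (0.2), pulled back to $T$, differ on the stable fundamental class $[T]$. ∎

## 6. Loop torsion and manifold bundles

It remains to prove Corollary 0.7. Let $A(F)$ be Waldhausen's $K$-theory spectrum, and let $\eta:\mathbb S[F]\to A(F)$ be its unit. Let $\chi(g)\in\pi_0\Gamma(B;A(F_b))$ be the parametrized Euler characteristic. We use three known results.

**6.1** ([DWW, §§8 and 10]). A fibration with finite base and fibres is fibre homotopy equivalent to a bundle of compact topological manifolds if and only if $\chi(g)$ lifts along the assembly map $\mathbb S[F_b]\otimes A(*)\to A(F_b)$.

**6.2** (see [LM] and [CCRY]). The topological Dennis trace is a natural map $A(F)\to\mathbb S[LF]$. Its composite with $\eta$ is $c$, and it sends $\chi(g)$ to $R(g)$. In particular, it sends $\chi(g)-\eta\,t(g)$ to $\omega(g)$.

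**6.3.** If $F$ is finite, simply connected and formal, the trace is rationally injective on the reduced groups $\pi_n\widetilde A(F)$. Indeed, Goodwillie [G1] identifies it rationally with Connes' operator
$$\widetilde{HC}_{n-1}(C_*(\Omega F;\mathbb Q))\to\widetilde{HH}_n(C_*(\Omega F;\mathbb Q)).$$
The kernel of this operator is the image of the periodicity operator. The latter vanishes on the reduced cyclic homology of a formal space, by Vigué-Poirrier [V].

*Proof of Corollary 0.7.* Suppose that $g$ is equivalent to a bundle of compact manifolds. By naturality of assembly, the composite of the assembly map and the trace factors through $c$. By 6.1 and 6.2, $R(g)$ then lies in the image of $c$, and so does $\omega(g)$. Since $\operatorname{ev}\circ c=\operatorname{id}$ and $\operatorname{ev}\circ\,\omega(g)=0$, we get $\omega(g)=0$. Thus $g$ composes.

Conversely, suppose that $g$ composes. Then $\omega(g)=0$ by Theorem 0.6. For a local system $W$ on $S^n$ with value $W_0$ at the base point, there is an exact sequence
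$$\pi_1W_0\to\pi_nW_0\to\pi_0\Gamma(S^n;W)\to\pi_0W_0.$$
The class $\chi(g)-\eta\,t(g)$ restricts to zero in $\pi_0A(F)=\mathbb Z$. So it comes from some $\xi\in\pi_nA(F)$.

By 6.2, the trace of $\xi$ lies in the image of $\pi_1\mathbb S[LF]$. This group is finite, because $LF$ is simply connected. By 6.3, the reduced component of $\xi$ has finite order, say $k$. Hence $k\xi$ comes from $\pi_nA(*)$ and lies in the image of the assembly map.

Let $g'$ be the pull-back of $g$ along a based map of degree $k$. Then $\chi(g')-\eta\,t(g')$ comes from $k\xi$. The unit $\eta$ also factors through the assembly map, so $\chi(g')$ lifts. By 6.1, $g'$ is equivalent to a bundle of compact topological manifolds.

Applying these two implications to positive multiples of $g$ proves the corollary. ∎
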